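\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\cV}{\mathcal V}

\title[Cremona groups and Hilbert's tenth problem]{Finite subgroups of Cremona groups\\ and Hilbert's tenth problem}
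\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a nontrivial finite group. We prove that for all large~$d$, no algorithm decides whether a birational action of $G$ on $\P^d$, given by formulas with rational coefficients, is linearizable over~$\C$, nor whether it is stably linearizable. This holds even for actions that are linearizable on every proper subgroup and, when $G$ has order two, for involutions with rational quotient. In particular, the conjugacy problem is unsolvable in the Cremona groups of large rank over the field of algebraic numbers.
\end{abstract}

\maketitle

\section{Introduction}

The study of the finite subgroups of the Cremona group $\Cr_d(k)$, the group of birational transformations of $\P^d$ over a field~$k$, goes back to Bertini and Kantor. The first thing one asks of such a subgroup is whether a birational change of coordinates turns it into a group of projective transformations. We say that an embedding $\rho:G\to\Cr_d(k)$ of a finite group is \emph{linearizable} if its image is conjugate to a subgroup of $\PGL_{d+1}(k)$, and \emph{stably linearizable} if it becomes so after adding variables on which $G$ acts trivially.

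Recognizing linearizable actions is one of the main problems of equivariant birational geometry (the ``linearization problem''; see \cite[\S9]{KT26}). As an action defined over $\Qbar$ is described by finitely many formulas, the problem has a precise algorithmic meaning:

\begin{question}\label{q:lin}
Given a finite group $G$ and an integer $d$, is there an algorithm that decides whether an embedding $G\to\Cr_d(\Qbar)$ is linearizable? whether it is stably linearizable?
\end{question}

Cornulier \cite{Cor} observed that finitely generated subgroups of Cremona groups have solvable word problem. For cyclic groups, the first half of Question~\ref{q:lin} reduces to the next of Dehn's problems:

\begin{question}\label{q:conj}
Is there an algorithm that decides whether two elements of $\Cr_d(\Qbar)$ are conjugate?
\end{question}

Linearization is well understood in the complex plane. An involution is linearizable if and only if it fixes no curve of positive genus (see Bayle and Beauville \cite{BB}), and Bogomolov and Prokhorov \cite{BP} showed that the same criterion governs stable linearizability. Pinardin, Sarikyan and Yasinsky \cite{PSY} have determined all linearizable finite subgroups of $\Cr_2(\C)$. In higher dimension many obstructions are known, among them the cohomology of the Picard group and the equivariant Burnside group of Kresch and Tschinkel \cite{KT22} (see \cite{KT26} for a survey), but no general criterion.

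On the algorithmic side, Truong \cite{Tru} proved that the existence of a birational map of given degree between two varieties can be decided. Poonen \cite{Poo11} proved that the existence of an automorphism of a given variety sending a given point into a given subvariety cannot. Other decision problems in algebraic geometry are discussed in \cite{Poo14}.

In this article we answer Questions~\ref{q:lin} and~\ref{q:conj} in the negative for all large~$d$. Our first theorem concerns involutions.

\begin{thmintro}\label{thA}
There exist an integer $d$, a linear involution $\sigma_\lin$ of $\A^d_\Q$, a nonrecursive set $A\subset\Z$ and an algorithm that attaches to each $\nu\in\Z$ an involution $\sigma_\nu\in\Cr_d(\Q)$, with the following properties: \begin{enumerate}
\item[(i)] for every $\nu$, the field of invariants of $\sigma_\nu$ is purely transcendental over $\Q$;
\item[(ii)] if $\nu\in A$, then $\sigma_\nu$ is conjugate to $\sigma_\lin$ in $\Cr_d(\Qbar)$;
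\item[(iii)] if $\nu\notin A$, then $\sigma_\nu$ is not stably linearizable over $\C$.
\end{enumerate}
\end{thmintro}

By (i), both the variety acted upon and its quotient are rational. The undecidability thus lies in the action itself.

\begin{cor*}
For all large $d$, the conjugacy problem in $\Cr_d(\Qbar)$ is unsolvable, even when one of the two elements is a fixed linear involution. Moreover, no recursive function of a linearizable involution bounds the degrees of some linearizing transformation and of its inverse.
\end{cor*}

Our second theorem shows that no nontrivial finite group behaves better, and that knowing the answer for its subgroups does not help.

\begin{thmintro}\label{thB}
Let $G$ be a nontrivial finite group. There exist an integer $d$, a faithful linear action $\rho_\lin$ of $G$ on $\A^d_\Q$, a nonrecursive set $A\subset\Z$ and an algorithm that attaches to each $\nu\in\Z$ an embedding $\rho_\nu:G\to\Cr_d(\Q)$, with the following properties: \begin{enumerate}
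\item[(i)] for every $\nu$ and every proper subgroup $H\subset G$, the restrictions of $\rho_\nu$ and $\rho_\lin$ to $H$ are conjugate in $\Cr_d(\Q)$;
\item[(ii)] if $\nu\in A$, then $\rho_\nu$ is conjugate to $\rho_\lin$ in $\Cr_d(\Qbar)$;
\item[(iii)] if $\nu\notin A$, then $\rho_\nu$ is not stably linearizable over $\C$.
\end{enumerate}
\end{thmintro}

Linearizable actions can be enumerated. It follows that no effectively enumerable list of computable obstructions detects all the non-linearizable actions of $G$ in dimension~$d$. The integer $d$ that we obtain depends on the size of a Diophantine definition of~$A$. We have not estimated it, and we prove nothing about small dimensions.

\medskip
Both theorems come from the study of varieties defined by equations of the shape
\[
\sum_{j=1}^M(\beta a_j+p)\,Q(\mathbf x_j)=0,
\]
where $Q$ is a system of quadratic forms with an action of $G$, where $p$ is a prime number, and where $\beta$ is a polynomial in the parameters whose zero locus modulo $p$ is not uniruled. Their geometry is tied to the zeros of $Q$ in two ways: \emph{a smooth zero of $Q$ fixed by $G$ linearizes the action, whereas a stable linearization forces $Q$ to have a nontrivial equivariant zero modulo~$p$}. The first assertion is proved by a projection. For the second, a stable linearization supplies, on a twisted form of the variety, a rational curve along which the $p$-adic valuation of $\beta$ goes from large to negative. The curve yields the required zero at the moment when this valuation equals $1/2$.

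It remains to encode Diophantine equations in such systems $Q$. We use the method by which Kim and Roush \cite{KR}, following Denef \cite{Den78}, settled Hilbert's tenth problem over $\C(t_1,t_2)$: integers are represented by points of an elliptic curve, and their products are detected by conics (see also Eisentr\"ager \cite{Eis04,Eis12}). Their theorem cannot be applied as it stands, because we need homogeneous quadratic equations, a smooth solution in characteristic zero in the positive case, and no solution in characteristic $p$ in the negative case.

The other ingredients also have antecedents. Projecting an intersection of quadrics from a linear subspace is classical (see \cite[\S2]{CTSSD}). Twisted forms are used to study group actions in Duncan and Reichstein \cite{DR}. Our valuative argument is a form of the specialization of $R$-equivalence (see Koll\'ar \cite{Kol}), used in the spirit of the degeneration method of Voisin \cite{Voi} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP}.

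\medskip
In \S\ref{sec:dioph}, we translate Diophantine equations into systems of quadratic forms, and in \S\ref{sec:G} we introduce the action of $G$. The varieties above are defined and parametrized in \S\ref{sec:sums}. The obstruction to stable linearization is the subject of \S\ref{sec:obs}. Theorems~\ref{thB} and~\ref{thA} are proved, in this order, in \S\ref{sec:proofs}.

\bigskip
\emph{Notation and terminology.} We set $\Lambda=\Z[s,t,b]$, where $s,t,b$ are indeterminates. A \emph{system} is a finite family $Q=(Q_i)_{i\in I}$ of quadratic forms in the same variables; we also view it as a vector-valued quadratic map. It is \emph{anisotropic} over a field if its only zero over that field is $0$. A zero is \emph{smooth} if the differentials of the $Q_i$ at this point are linearly independent.

Let $G$ act linearly on $\Z^n$ and by automorphisms on a field $L$. A vector of $L^n=\Z^n\otimes L$ is \emph{equivariant} if it is invariant under the diagonal action. The valuation of a vector is the minimum of the valuations of its coordinates.

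\section{From Diophantine equations to systems of quadratic forms}\label{sec:dioph}

\subsection{Statement}

Throughout \S\ref{sec:dioph}, we fix a prime number $p\equiv1\pmod 4$.

\begin{prop}\label{prop:dioph}
There exist a nonrecursive set $A\subset\Z$ and an algorithm that attaches to each $\nu\in\Z$ a system $Q_\nu$ over $\Lambda$, in variables $x_0,x_1,\dots$, such that the numbers of forms and of variables do not depend on $\nu$ and such that: \begin{enumerate}
\item[(i)] if $\nu\in A$, then $Q_\nu$ has a smooth zero over $\Qbar(s,t,b)$ with $x_0=1$;
\item[(ii)] if $\nu\notin A$, then $Q_\nu$ is anisotropic over $\Omega(s,t,b)$ for every field $\Omega$ of characteristic~$p$.
\end{enumerate}
\end{prop}

\subsection{Proportionality conditions}

For $u,u'\in\Z[i]^2$, write $u\parallel u'$ if $\det(u,u')=0$.

\begin{lem}\label{lem:parallel}
There exist a nonrecursive set $A\subset\Z$ and nonzero linear forms $\lambda_1,\mu_1,\dots,\lambda_l,\mu_l$ with integer coefficients, in symbols $e_1,e_2,e_3,f_1,\dots,f_m$, with the following property. Let $\nu\in\Z$ and set $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(\nu,0)$. Then $\nu\in A$ if and only if there exist $f_1,\dots,f_m\in\Z[i]^2$ such that $\lambda_j\parallel\mu_j$ for all $j$.
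\end{lem}

\begin{proof}
Every recursively enumerable subset of $\Z$ is Diophantine (Davis, Putnam, Robinson, Matiyasevich \cite{Mat}), and $\Z$ is a Diophantine subset of $\Z[i]$ (Denef \cite{Den75}). Hence there is a finite set of polynomial equations over $\Z[i]$, with a parameter $\nu$, such that the set $A$ of those $\nu\in\Z$ for which they have a solution in $\Z[i]$ is not recursive. We may take the coefficients in $\Z$ by replacing $i$ with a new unknown whose square is $-1$; by complex conjugation, this does not change~$A$. After introducing further unknowns, we may assume that each equation reads $x=1$, $x=\nu$, $x+y=z$ or $xy=z$.

To each unknown $x$, attach two unknown vectors $f_x$, $f'_x$ subject to
\[
f_x\parallel e_1,\qquad f'_x\parallel e_2,\qquad f_x+f'_x\parallel e_1+e_2 .
\]
These conditions say that $f_x=(x,0)$ and $f'_x=(0,x)$ for some $x\in\Z[i]$. The four types of equations then become, respectively,
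\[
f_x-e_1\parallel e_2,\qquad f_x-e_3\parallel e_2,\qquad f_x+f_y-f_z\parallel e_2,\qquad f_z+f'_x\parallel f_y+e_2 .\qedhere
\]
\end{proof}

We fix these data once and for all.

\subsection{Conics over the square of an elliptic curve}

Let $E$ be the elliptic curve $y^2=x^3-x$ over $\Z[1/2]$ and let $\varphi:E\to\P^1$ be the morphism defined by $y$. Let $\Omega$ be an algebraically closed field of characteristic $0$ or $p$. The endomorphism ring of $E_\Omega$ is $\Z[i]$ in both cases, since $E$ has ordinary reduction at primes $p\equiv1\pmod4$.

Let $L=\Omega(E^2)$. A point $P\in E(L)$ is a morphism $E^2_\Omega\to E_\Omega$, hence the sum of a constant and of a homomorphism. We call the latter the \emph{linear part} $[P]\in\Z[i]^2$ of $P$. The two projections $P_1,P_2\in E(L)$ have linear parts $(1,0)$ and $(0,1)$.

\begin{lem}\label{lem:conic}
Let $P,P'\in E(L)$ be such that $\varphi(P),\varphi(P')\in L^*$. The conic
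\begin{equation}\label{eq:conic}
T_0^2=\varphi(P)T_1^2+\varphi(P')T_2^2
\end{equation}
has an $L$-point if and only if $[P]\parallel[P']$.
\end{lem}

\begin{proof}
If $[P]\parallel[P']$, the image of $(P,P'):E^2_\Omega\to E^2_\Omega$ has dimension at most $1$. The conic is defined over the function field of this image, so it has a point by Tsen's theorem.

Otherwise $(P,P')$ is an isogeny followed by a translation. It therefore factors as a purely inseparable morphism, of odd degree, followed by a finite \'etale morphism. As $\varphi$ is a uniformizer at $(0,0)\in E$, the function field of the target has a valuation with value group $\Z^2$ that sends $\varphi\circ\mathrm{pr}_1$ and $\varphi\circ\mathrm{pr}_2$ to a basis. Any extension of this valuation to $L$ has odd ramification index. The values of $1$, $\varphi(P)$ and $\varphi(P')$ are thus pairwise distinct modulo $2$, and \eqref{eq:conic} has no nontrivial solution.
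\end{proof}

View $\lambda_j$ and $\mu_j$ as morphisms $E^3\times E^m\to E$. Let
\[
\cV\subset E^3\times E^m\times(\P^2)^l
\]
be the closed subscheme, over $\Z[1/2]$, defined by the following condition for each~$j$: if $\varphi(\lambda_j)=(u_0:u_1)$ and $\varphi(\mu_j)=(v_0:v_1)$, the $j$th point $(T_0:T_1:T_2)$ satisfies the homogenization
\[
u_1v_1T_0^2=u_0v_1T_1^2+u_1v_0T_2^2
\]
of \eqref{eq:conic}. Let $\cV^0\subset\cV_\Q$ be the open subset on which all $\varphi(\lambda_j)$ and $\varphi(\mu_j)$ are finite and nonzero. It is a fibre product of smooth conics over a dense open subset of $(E^3\times E^m)_\Q$. Hence it is integral and smooth over $E^3_\Q$, and its nonempty fibres over $E^3_\Q$ are geometrically integral.

For $\nu\in\Z$, let $V_\nu$ be the fibre of $\cV$ above $(P_1,P_2,\nu P_1)\in E^3(L)$. When $\Omega=\Qbar$, let $V^0_\nu$ be the corresponding fibre of $\cV^0$.

\begin{lem}\label{lem:V}
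If $V_\nu(L)\neq\varnothing$, then $\nu\in A$. If $\nu\in A$ and $\Omega=\Qbar$, then $V^0_\nu(L)$ is Zariski dense in $V^0_\nu$.
\end{lem}

\begin{proof}
Consider a point of $V_\nu(L)$. If $[\lambda_j]$ and $[\mu_j]$ were not proportional at this point, then $\lambda_j$ and $\mu_j$ would be nonconstant, so that $\varphi(\lambda_j),\varphi(\mu_j)\in L^*$, and Lemma~\ref{lem:conic} would be contradicted. Thus $\nu\in A$ by Lemma~\ref{lem:parallel}.

Conversely, let $f\in E(L)^m$ be a point whose linear parts satisfy the conditions of Lemma~\ref{lem:parallel}. Its translates by $E(\Qbar)^m$ have the same linear parts and are Zariski dense in $E^m_L$. Above those that lie in the image of $V^0_\nu$, the fibre of $V^0_\nu$ is isomorphic to $(\P^1_L)^l$, by Lemma~\ref{lem:conic}.
\end{proof}

\subsection{Passage to quadratic forms}

A Veronese embedding presents any projective variety as an intersection of quadrics, but the equations so obtained are redundant and have no smooth zero. We remove the redundancy with auxiliary variables.

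\begin{lem}\label{lem:veronese}
Let $R$ be a ring. Let $F_1,\dots,F_u$, $g_1,\dots,g_c$, $h\in R[X_0,\dots,X_N]$ be forms of the same degree $D\geq1$. One can write down a system $Q$ over $R[b]$, with a distinguished variable $x_0$, whose numbers of forms and of variables depend only on $u,c,N,D$, and such that for every field $K$ of characteristic $\neq2$ and every homomorphism $R[b]\to K$: \begin{enumerate}
\item[(i)] if $b$ is not a square in $K$ and $Q$ has a nontrivial zero over $K$, there is a point of $\P^N(K)$ at which either all $F_i$ vanish, or all $g_a$ vanish and $h$ does not;
\item[(ii)] if the $F_i$ and $g_a$ have a common zero $\xi\in K^{N+1}$ such that $\xi_0=1$, $h(\xi)\neq0$ and the $dg_a$ are linearly independent at $\xi$, then $Q$ has a smooth zero over $K$ with $x_0=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Take one variable $x_\alpha$ for each monomial $\alpha$ of degree at most $D$ in $X_1,\dots,X_N$, and write $x_0$ for the variable attached to the monomial $1$. These are the coordinates of the Veronese embedding of degree $D$. Every form $F$ of degree $D$ corresponds to a linear form $\widetilde F(x)$. For each $\alpha$ of degree at least $2$, choose a factorization $\alpha=\alpha'\alpha''$ into monomials of smaller degree. The system $Q$ consists of the following forms, where a new pair of variables $(y,w)$ is introduced for each form in (b) and in (c): \begin{enumerate}
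\item[(a)] $x_0x_\alpha-x_{\alpha'}x_{\alpha''}$ for $\deg\alpha\geq2$, and $x_0\widetilde g_a(x)$ for all $a$;
\item[(b)] $q(x)-x_0y$, where $q$ runs over the binomial quadrics that define the Veronese variety and over the forms $\widetilde F_i^2$;
\item[(c)] $\widetilde F_i(x)^2-\widetilde h(x)y$ for all $i$;
\item[(d)] $w^2-by^2-x_0^2$ for each pair $(y,w)$.
\end{enumerate}

For (i), consider a nontrivial zero. By (d), we have $x\neq0$. If $x_0=0$, then (b) shows that $x$ represents a point of $\P^N(K)$ at which all $F_i$ vanish. If $x_0\neq0$, then (a) shows that $x$ represents a point of $\P^N(K)$ at which all $g_a$ vanish. Should $h$ vanish at this point, then so do the $F_i$, by (c).

For (ii), set $x_\alpha=\alpha(\xi)$ and $(y,w)=(0,1)$ for all pairs. This is a zero of $Q$. On the affine space $x_0=1$, the first forms in (a) have independent differentials and define a copy of $\A^N$, on which the remaining forms in (a) restrict to the $g_a(1,X_1,\dots,X_N)$. By Euler's relation, the latter have independent differentials at $\xi$. Hence the forms in (a), which involve only $x$, have independent differentials. Modulo the $dx_\alpha$, the differential of each form in (b) or (c) is a nonzero multiple of its own $dy$, and that of each form in (d) is its own $2\,dw$. The zero is therefore smooth.
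\end{proof}

\subsection{Proof of Proposition~\ref{prop:dioph}}

Embed $E$ in $\P^2$ and $E^m\times(\P^2)^l$ in some $\P^N$, with coordinates numbered so that $X_0$ does not vanish identically on $\cV^0$. Let $F_1,\dots,F_u$ be multihomogeneous forms with integer coefficients that define $\cV$ in $E^3\times\P^N$. Let $c$ be the codimension of $\cV^0$ in $(E^3\times\P^N)_\Q$. As $\cV^0$ is smooth, we can choose $c$ of these forms, say $g_1,\dots,g_c$, that define $\cV$ in an open neighbourhood of the generic point of $\cV^0$. Let $h$ be a multihomogeneous form with integer coefficients that vanishes outside this neighbourhood, in the $\Z[1/2]$-scheme $E^3\times\P^N$, but not identically on $\cV^0$. Then, in every characteristic other than~$2$:
\begin{equation}\label{eq:gh}
\text{a point of $E^3\times\P^N$ at which $g_1=\dots=g_c=0$ and $h\neq0$ lies on $\cV$.}
\end{equation}
After multiplying the $g_a$ and $h$ by positive powers of $X_0$, and replacing each $F_i$ with its products by all monomials of a suitable degree, we may assume that all these forms have the same degree $D$ in $X_0,\dots,X_N$.

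Let $\mathcal U\subset\cV^0$ be the open subset on which $X_0h\neq0$ and on which the differentials of the $g_a$ with respect to $X_0,\dots,X_N$ are independent. It is dense, since $\cV^0$ is smooth over $E^3_\Q$. Its image in $E^3_\Q$ is a dense open subset, which therefore meets the prime divisor $\{P_3=\nu P_1\}$ for all $\nu$ outside a finite set $\Sigma$. None of the data chosen so far depends on $\nu$.

Let $R=\Z[s,s',t,t']/(s'^2-s^3+s,\;t'^2-t^3+t)$, so that $P_1=(s:s':1)$ and $P_2=(t:t':1)$. Given $\nu$, compute homogeneous coordinates of $\nu P_1$ in $R$, not all divisible by $p$. Since $R$ localized at $pR$ is a discrete valuation ring, they reduce modulo $p$ to homogeneous coordinates of $\nu P_1$. Substitute the coordinates of $P_1,P_2,\nu P_1$ into $F_i$, $g_a$, $h$ and apply Lemma~\ref{lem:veronese}. This yields a system $Q'_\nu$ over $R[b]$.

If $\nu\in A\setminus\Sigma$, the fibre of $\mathcal U$ is a nonempty open subset of $V^0_\nu$, so it has a point over $\Qbar(E^2)$ by Lemma~\ref{lem:V}. By Lemma~\ref{lem:veronese}~(ii), the system $Q'_\nu$ then has a smooth zero over $\Qbar(E^2)(b)$ with $x_0=1$.

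Now let $\Omega$ be algebraically closed of characteristic $p$, and suppose that $Q'_\nu$ has a nontrivial zero over $\Omega(E^2)(b)$. By Lemma~\ref{lem:veronese}~(i) and \eqref{eq:gh}, the scheme $V_\nu$ has a point over this field. Being projective, it has a point over $\Omega(E^2)$, whence $\nu\in A$ by Lemma~\ref{lem:V}.

Finally, $R[b]$ is a free $\Lambda$-module with basis $1,s',t',s't'$. Expand the variables and the forms of $Q'_\nu$ in this basis, and write $x_0$ again for the first coordinate of $x_0$. We obtain a system $Q_\nu$ over $\Lambda$. For $\Omega=\Qbar$ or $\Omega$ of characteristic $p$, its zeros over $\Omega(s,t,b)$ are the zeros of $Q'_\nu$ over $\Omega(E^2)(b)$, and smooth zeros correspond to smooth zeros. Thus $Q_\nu$ has the required properties, except possibly for the finitely many $\nu\in A\cap\Sigma$. To these we assign the system attached to a fixed element of $A\setminus\Sigma$. \qed

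\section{Systems of quadratic forms with a group action}\label{sec:G}

From now on, we fix a nontrivial finite group $G$ and a prime number $p>|G|$ with $p\equiv1\pmod4$. We let $\Omega=\overline{\F}_p(\xi_g\,;\,g\in G)$, where the $\xi_g$ are indeterminates that $G$ permutes by translation. The group $G$ acts trivially on $s,t,b$.

\begin{defn}
A \emph{marked $G$-system} consists of a linear action of $G$ on some $\Z^n$, of a nonzero invariant linear form $\ell:\Z^n\to\Z$, and of a system $(Q_i)_{i\in I}$ on $\Lambda^n$ indexed by a finite $G$-set, such that $Q_{gi}(gx)=Q_i(x)$. A \emph{marked zero} is a smooth zero at which $\ell=1$. The system is \emph{$G$-anisotropic} if it has no nonzero equivariant zero over $\Omega(s,t,b)$.
\end{defn}

When we speak of a zero \emph{fixed} by a subgroup of $G$, the action on the scalars is understood to be trivial.

\begin{lem}\label{lem:QH}
For every proper subgroup $H\subset G$, there is a $G$-anisotropic marked $G$-system $Q^H$ that has a marked zero over $\Q(s,t,b)$ fixed by $H$. When $H$ is trivial, the action of $G$ on the variables is faithful.
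\end{lem}

\begin{proof}
Take variables $e_\gamma$ indexed by $\gamma\in G/H$ and permuted by $G$, two invariant variables $u,w$, the linear form $\ell=u$, and the quadratic forms
\[
e_\gamma^2-ue_\gamma\quad(\gamma\in G/H),\qquad w^2-u^2-b\Big(\sum_\gamma e_\gamma-u\Big)^2 .
\]
The point with $u=w=e_H=1$ and all other coordinates equal to $0$ is a marked zero fixed by $H$.

At an equivariant zero, $u$ is invariant and the $e_\gamma$ are the conjugates of $e_H\in\{0,u\}$. They are thus all equal. Hence $w^2=(1+c^2b)u^2$, with $c=-1$ or $c=[G:H]-1$. As $c\neq0$ in $\Omega$, the element $1+c^2b$ is not a square in $\Omega(s,t,b)$. It follows that $u=w=0$, and then that all $e_\gamma$ vanish.
\end{proof}

\begin{rmk}\label{rmk:two}
If $G$ has order $2$, we use a simpler system as $Q^{\{1\}}$: the single form $u^2-e^2$, with $\ell=u$, where the generator of $G$ fixes $u$ and negates $e$. It has the marked zero $(1,1)$. At an equivariant zero, $e=\pm u$ is both invariant and anti-invariant, hence is zero.
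\end{rmk}

The next construction expresses the disjunction of two systems.

\begin{lem}\label{lem:join}
From two marked $G$-systems $Q$ and $Q'$, one can write down a marked $G$-system $Q*Q'$, whose variables include those of $Q$ and of $Q'$, such that: \begin{enumerate}
\item[(i)] if $Q$ or $Q'$ has a marked zero over an extension of $\Q(s,t,b)$, fixed by a subgroup $H\subset G$, then so does $Q*Q'$, over the same field;
\item[(ii)] if $Q$ and $Q'$ are $G$-anisotropic, then so is $Q*Q'$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x,I,\ell$ and $x',I',\ell'$ for the variables, index sets and linear forms of $Q$ and $Q'$. Introduce pairs of variables $(y_i,w_i)$ for $i\in I\sqcup I'$, permuted by $G$. Let $Q*Q'$ be marked by $\ell+\ell'$ and consist of the forms
\begin{gather*}
Q_i(x)-\ell'(x')y_i\quad(i\in I),\qquad Q'_i(x')-\ell(x)y_i\quad(i\in I'),\qquad \ell(x)\ell'(x'),\\
w_i^2-by_i^2-\big(\ell(x)+\ell'(x')\big)^2\quad(i\in I\sqcup I').
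\end{gather*}

Let $x$ be a marked zero of $Q$. Setting $x'=0$, $y_i=0$ and $w_i=1$ gives a zero of $Q*Q'$ with the same stabilizer. The differentials at this point are the $dQ_i$ for $i\in I$, the $-dy_i$ for $i\in I'$, the form $d\ell'$, and the $2(dw_i-d\ell-d\ell')$. They are independent. By symmetry, this proves (i).

For (ii), consider an equivariant zero. By symmetry we may assume that $\ell'(x')=0$. Then $Q(x)=0$, so $x=0$. It follows that $Q'(x')=0$, so $x'=0$. Finally $w_i^2=by_i^2$, which forces $y_i=w_i=0$.
\end{proof}

\begin{prop}\label{prop:G}
There exist a nonrecursive set $A\subset\Z$ and an algorithm that attaches to each $\nu\in\Z$ a marked $G$-system $\mathcal Q_\nu$ such that: \begin{enumerate}
\item[(i)] the underlying $G$-module $\Z^n$ is faithful and, like $\ell$ and the number $r$ of forms, is independent of $\nu$;
\item[(ii)] for every proper subgroup $H\subset G$, the system $\mathcal Q_\nu$ has an explicit marked zero over $\Q(s,t,b)$ fixed by $H$;
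\item[(iii)] if $\nu\in A$, then $\mathcal Q_\nu$ has a marked zero over $\Qbar(s,t,b)$ fixed by $G$;
\item[(iv)] if $\nu\notin A$, then $\mathcal Q_\nu$ is $G$-anisotropic.
\end{enumerate}
\end{prop}

\begin{proof}
Give the system $Q_\nu$ of Proposition~\ref{prop:dioph} the trivial action and the linear form $\ell=x_0$. Combine it successively, by Lemma~\ref{lem:join}, with the systems $Q^H$ for all proper subgroups $H$.
\end{proof}

\section{Weighted sums of copies of a system}\label{sec:sums}

\subsection{Projection from a smooth zero}

\begin{lem}\label{lem:sum}
Let $K$ be a field of characteristic $0$ and $Q$ a system of $r$ linearly independent quadratic forms on $U=K^n$. Let $M\geq2r+1$ and $\psi_1,\dots,\psi_M\in K^*$. Let $Z\subset U^M$ be the subscheme defined by $\sum_j\psi_jQ(\mathbf x_j)=0$. \begin{enumerate}
\item[(i)] The scheme $Z$ is a geometrically integral complete intersection of codimension~$r$. It is smooth at every point whose components $\mathbf x_j$ span $U$.
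\item[(ii)] Let $x^0\in U$ be a smooth zero of $Q$, let $U_0\subset U$ be a hyperplane not containing $x^0$, and let $\pi:U\to U_0$ be the projection along $x^0$. The morphism $Z\to U_0^r\times U^{M-r}$ that applies $\pi$ to the first $r$ components is birational.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), we may assume $K$ algebraically closed. The differentials of the $r$ equations are dependent at a point of $U^M$ if and only if all $\mathbf x_j$ lie in the kernel of some nontrivial linear combination of the $Q_i$. Such a kernel is a proper subspace of $U$. This proves the assertion on smoothness, and shows that the locus of dependence has dimension at most $(r-1)+(n-1)M\leq nM-r-2$. Every irreducible component of $Z$ has dimension at least $nM-r$. Hence $Z$ is a complete intersection, regular in codimension~$1$, and therefore normal. Being a cone, it is connected, so it is integral.

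For (ii), write $\mathbf x_j=t_jx^0+\mathbf x'_j$ with $\mathbf x'_j\in U_0$, for $j\leq r$. The equations of $Z$ become
\[
\sum_{j\leq r}t_j\psi_j\,dQ_{x^0}(\mathbf x'_j)=-\sum_{j\leq r}\psi_jQ(\mathbf x'_j)-\sum_{j>r}\psi_jQ(\mathbf x_j).
\]
These are $r$ linear equations in $t_1,\dots,t_r$. The map $dQ_{x^0}:U\to K^r$ is surjective and kills $x^0$, so it is surjective on $U_0$. The determinant of the linear system is thus a nonzero polynomial on $U_0^r$. Above the locus where it does not vanish, our morphism is an isomorphism. As $Z$ is integral, the morphism is birational.
\end{proof}

\subsection{An auxiliary hypersurface}

Fix an integer $M\geq1$ and indeterminates $a=(a_1,\dots,a_M)$ and $\zeta$.

\begin{lem}\label{lem:beta}
There is a polynomial $\beta\in\Z[s,t,b,a,\zeta]$, monic in $\zeta$, whose reduction $\overline\beta$ modulo $p$ has the following properties: \begin{enumerate}
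\item[(i)] as a polynomial in $\zeta$, it is separable and irreducible over $\Omega(s,t,b,a)$, and it has a root in $\F_p(s,t,b)((a_1))\cdots((a_M))$;
\item[(ii)] if $\kappa=\F_p(s,t,b,a)[\zeta]/(\overline\beta)$, then for every field $K$, every field homomorphism $\kappa\to K(\tau)$ takes its values in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c_1,\dots,c_{M+3}$ denote the elements $a_1s,a_1t,a_1b,a_1,\dots,a_M$. They are algebraically independent and generate $\F_p(s,t,b,a)$. Let $\kappa$ be obtained from this field by adjoining square roots of all the $1+c_i^3$. These elements are independent modulo squares in $\Omega(s,t,b,a)$, and they are squares in the field of iterated Laurent series. Choose a primitive element of $\kappa$ that is integral over $\F_p[s,t,b,a]$, and let $\beta$ be a monic lift of its minimal polynomial. Then (i) holds.

As $p\geq5$, the curve $y^2=1+x^3$ has genus $1$ in characteristic $p$. By L\"uroth's theorem, all of its $K(\tau)$-points are constant. Since $\kappa$ is generated by coordinates of points of this curve, (ii) follows.
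\end{proof}

\subsection{The varieties $X(Q)$}\label{subsec:X}

Let $Q$ be a system of $r$ quadratic forms on $\Lambda^n$ that has a smooth zero over $\Q(s,t,b)$. The forms $Q_i$ are then linearly independent, and $r<n$ by Euler's relation. Fix $M\geq2n$, and fix $\beta$ as in Lemma~\ref{lem:beta}. Write $z=(s,t,b,a,\zeta)$ for the coordinates of $\A^{M+4}_\Q$ and set
\[
\psi_j=\beta a_j+p\qquad(1\leq j\leq M).
\]
Let $S\subset\A^{M+4}_\Q$ be the dense open subset on which no $\psi_j$ vanishes and the $Q_i$ are linearly independent. Let $U=\A^n_\Q$. We define $X(Q)\subset S\times U^M$ by
\begin{equation}\label{eq:X}
\sum_{j=1}^M\psi_j\,Q(\mathbf x_j)=0 .
\end{equation}
By Lemma~\ref{lem:sum}~(i), the morphism $X(Q)\to S$ is a relative complete intersection, hence is flat, and its fibres are geometrically integral. Therefore $X(Q)$ is geometrically integral, of dimension $M+4+nM-r$. If $Q$ is a marked $G$-system, then $G$ acts on $X(Q)$, trivially on $S$ and diagonally on $U^M$.

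\begin{prop}\label{prop:lin}
Suppose that $Q$ is a marked $G$-system, and let $U_0\subset U$ be the kernel of $\ell$. Let $k$ be a field of characteristic $0$. A marked zero of $Q$ over $k(s,t,b)$, fixed by a subgroup $H\subset G$, determines an $H$-equivariant birational map
\[
X(Q)_k\dashrightarrow\big(\A^{M+4}\times U_0^r\times U^{M-r}\big)_k .
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:sum}~(ii) over $k(z)$ to the marked zero $x^0$. The projection $\pi(x)=x-\ell(x)x^0$ is $H$-equivariant.
\end{proof}

\section{A valuative obstruction to stable linearization}\label{sec:obs}

\subsection{Statement}

We keep the notation of \S\ref{subsec:X}, and we assume that $Q$ is a marked $G$-system.

\begin{thm}\label{thm:obs}
Suppose that $Q$ is $G$-anisotropic. Then for no $e\geq0$ is $X(Q)\times\A^e$, with trivial action on $\A^e$, equivariantly birational over $\Qbar$ to a projective space on which $G$ acts by projective transformations.
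\end{thm}

\subsection{Preliminary remarks}

Let $\mathcal L=\Omega(s,t,b)((a_1))\cdots((a_M))$, on which $G$ acts through $\Omega$.

\begin{lem}\label{lem:springer}
If $Q$ is $G$-anisotropic, the system $\sum_ja_jQ(\mathbf x_j)$ has no nonzero equivariant zero over $\mathcal L((\tau))$.
\end{lem}

\begin{proof}
Consider the natural valuation of $\mathcal L((\tau))$, with value group $\Z^{M+1}$ and residue field $\Omega(s,t,b)$. A nonzero equivariant vector $\mathbf x_j$ can be written $m_j\mathbf x'_j$, where $m_j$ is a Laurent monomial in $a_1,\dots,a_M,\tau$ and $\mathbf x'_j$ has valuation~$0$. The residue of $\mathbf x'_j$ is nonzero and equivariant, so the vector $Q(\mathbf x'_j)$ has valuation~$0$. Hence $a_jQ(\mathbf x_j)$ has the same valuation as $a_jm_j^2$. For distinct $j$ these valuations are distinct modulo~$2$, so the sum cannot vanish.
\end{proof}

Fix a valuation $v$ on $\Qbar$ with $v(p)=1$. Its value group is $\Q$ and its residue field is $\overline\F_p$. Extend it to the Gauss valuation of $\Qbar((\xi_g)_{g\in G},s,t,b,a)$, and let $K_0$ be the completion. The residue field of $K_0$ is $\Omega(s,t,b,a)$. By Lemma~\ref{lem:beta}~(i), the algebra
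\[
K'=K_0[\zeta]/(\beta)
\]
is an unramified field extension of $K_0$. The group $G$ acts faithfully on $K'$ through the $\xi_g$ and preserves $v$. The residue field $\kappa'$ of $K'$ embeds equivariantly in $\mathcal L$ over $\Omega(s,t,b,a)$. The fixed field $K=K'^G$ is complete. We denote by $z^0\in K^{M+4}$ the tautological point $(s,t,b,a,\zeta)$ and by $\eta\in\kappa'^{M+4}$ its reduction.

For $\theta\in\mathbf R$, let $v_\theta$ be the valuation of $K'(\tau)$ defined by
\[
v_\theta\Big(\sum c_i\tau^i\Big)=\min_i\big(v(c_i)+i\theta\big).
\]
It is $G$-invariant. The following facts can be read off from Newton polygons. \begin{itemize}
\item For $f\neq0$, the function $\theta\mapsto v_\theta(f)$ is continuous and piecewise affine, with finitely many pieces, integer slopes and rational constant terms.
\item If $f$ is regular at $0$, then $v_\theta(f)\to v(f(0))$ as $\theta\to+\infty$. If $f$ is regular at $\infty$, then $v_\theta(f)\to v(f(\infty))$ as $\theta\to-\infty$.
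\item For $\theta\in\Q$, the value group of $v_\theta$ is $\Q$ and its residue field is $\kappa'(\overline\tau)$, where $\overline\tau$ is the residue of $\tau/c$ for some $c\in\Qbar$ with $v(c)=\theta$. If moreover $v_\theta(f)=0$, the right derivative at $\theta$ of the function attached to $f$ is the order of vanishing of the residue of $f$ at $\overline\tau=0$.
\end{itemize}

The next lemma says that a rational curve starting near $z^0$ has to move away from the hypersurface $\beta=0$ before its reduction can move away from $\eta$.

\begin{lem}\label{lem:path}
Let $z(\tau)\in K(\tau)^{M+4}$ be regular at $0$ and at $\infty$. Suppose that $z(0)$ is integral and reduces to $\eta$, that $v(\beta(z(0)))>1$, and that $v(\beta(z(\infty)))<0$. Then there is $\theta\in\Q$ such that $v_\theta(\beta(z(\tau)))=1/2$ and such that $z(\tau)$ is integral for $v_\theta$, with residue $\eta$.
\end{lem}

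\begin{proof}
The function $\theta\mapsto v_\theta(\beta(z(\tau)))$ is greater than $1$ for $\theta\gg0$ and negative for $\theta\ll0$. Let $\theta_1$ be the largest real number at which it takes the value $1/2$. Then $\theta_1\in\Q$, and the function is positive on $[\theta_1,\infty)$.

It suffices to show that $v_{\theta_1}(z(\tau)-z(0))>0$. Suppose not. As $v_\theta(z(\tau)-z(0))>0$ for $\theta\gg0$, there is a largest $\theta_2\geq\theta_1$ such that $v_{\theta_2}(z(\tau)-z(0))=0$, and $\theta_2$ is rational. The vector $z(\tau)$ is integral for $v_{\theta_2}$, and its residue $\overline z\in\kappa'(\overline\tau)^{M+4}$ differs from $\eta$. By the maximality of $\theta_2$, every nonzero coordinate of $\overline z-\eta$ vanishes at $\overline\tau=0$. Thus $\overline z$ is nonconstant, is regular at $0$, and satisfies $\overline z(0)=\eta$.

The first $M+3$ coordinates of $\eta$ are algebraically independent over $\F_p$, hence so are those of $\overline z$. In addition $\overline\beta(\overline z)=0$, because $\theta_2\geq\theta_1$. Therefore $\overline z$ defines a field homomorphism $\kappa\to\kappa'(\overline\tau)$ whose image is not contained in $\kappa'$. This contradicts Lemma~\ref{lem:beta}~(ii).
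\end{proof}

\subsection{Proof of Theorem~\ref{thm:obs}}

Let $Y$ be the twist of $X(Q)_K$ by the $G$-torsor $\mathrm{Spec}(K')$. It is a geometrically integral variety over $K$. Its $K$-points are the solutions $(z,\mathbf x_1,\dots,\mathbf x_M)$ of \eqref{eq:X} such that $z\in S(K)$ and the $\mathbf x_j\in K'^n$ are equivariant. Its $K(\tau)$-points are described in the same way, using $K'(\tau)$.

We first exhibit two smooth $K$-points of $Y$. Let $z^1=(s,t,b,1,\dots,1,1/p)\in K^{M+4}$. We have $\beta(z^0)=0$, and $v(\beta(z^1))<0$ since $\beta$ is monic in $\zeta$. At each of $z^0$ and $z^1$, the $\psi_j$ are nonzero and all equal. The coordinates $s,t,b$ being algebraically independent, both points lie in $S(K)$. By Galois descent, $K'^n$ has a basis $u_1,\dots,u_n$ consisting of equivariant vectors. Set
\[
\mathbf x_{2j-1}=u_j,\quad \mathbf x_{2j}=\sqrt{-1}\,u_j\quad(1\leq j\leq n),\qquad \mathbf x_j=0\quad(j>2n).
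\]
This defines a $K$-point of $Y$ above $z^0$ and another above $z^1$. Both are smooth, by Lemma~\ref{lem:sum}~(i).

Suppose now that $X(Q)\times\A^e$ is equivariantly birational to a projective space over $\Qbar$. After twisting, some dense open subset $W\subset Y\times\A^e_K$ is isomorphic to an open subset of a Severi--Brauer variety over $K$. As $K$ is complete, every $v$-adic neighbourhood of a smooth $K$-point of $Y\times\A^e_K$ is Zariski dense, by the implicit function theorem. We can therefore find $y_0,y_1\in W(K)$ whose images in $S(K)$ are as close as we wish to $z^0$ and $z^1$. In particular the Severi--Brauer variety has a $K$-point, so it is a projective space over $K$.

The line through $y_0$ and $y_1$, parametrized so as to pass through them at $\tau=0$ and $\tau=\infty$, gives a $K(\tau)$-point $(z(\tau),\mathbf x_1(\tau),\dots,\mathbf x_M(\tau))$ of $Y$. Provided that $y_0$ and $y_1$ were chosen close enough to the two smooth points, the $\mathbf x_j(\tau)$ are not all zero and $z(\tau)$ satisfies the hypotheses of Lemma~\ref{lem:path}. Let $\theta$ be given by that lemma. Multiplying all $\mathbf x_j(\tau)$ by the same element of $\Qbar^*$, we may assume that the minimum of their valuations for $v_\theta$ is $0$. Dividing \eqref{eq:X} by $\beta$ gives
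\[
\sum_{j=1}^M\Big(a_j+\frac p\beta\Big)Q(\mathbf x_j(\tau))=0,
\]
where $a_j$, $\beta$ and the coefficients of $Q$ are evaluated at $z(\tau)$. Now $v_\theta(p/\beta)=1/2$, and $z(\tau)$ has residue $\eta$. Taking residues, we obtain a nonzero equivariant zero of $\sum_ja_jQ(\mathbf x_j)$ over $\kappa'(\overline\tau)\subset\mathcal L((\overline\tau))$. This contradicts Lemma~\ref{lem:springer}. \qed

\section{Undecidability of linearization}\label{sec:proofs}

\subsection{Arbitrary finite groups}\label{subsec:B}

We prove Theorem~\ref{thB}. Let $A$, $\mathcal Q_\nu$, $n$, $r$ be as in Proposition~\ref{prop:G}. Take $M=2n$ and fix $\beta$; neither depends on $\nu$. Set $X_\nu=X(\mathcal Q_\nu)$ and $d=M+4+nM-r$. Identify $\A^d_\Q$ with $\A^{M+4}\times U_0^r\times U^{M-r}$, and let $\rho_\lin$ be the linear action of $G$ on this space. It is faithful, because $M>r$.

Apply Proposition~\ref{prop:lin} to the explicit marked zero given by Proposition~\ref{prop:G}~(ii) for the trivial subgroup. This yields a birational map $X_\nu\dashrightarrow\A^d_\Q$. Let $\rho_\nu$ be the action of $G$ on $X_\nu$, transported by this map. The map is a projection and its inverse is given by Cramer's rule, so $\rho_\nu$ can be computed from $\nu$. It is faithful, since the projection of $X_\nu$ to the last factor $U$ is dominant and equivariant.

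Assertions (i) and (ii) of Theorem~\ref{thB} follow from Proposition~\ref{prop:lin}, applied to the marked zeros provided by Proposition~\ref{prop:G}~(ii) and~(iii).

Let $\nu\notin A$, and suppose that $\rho_\nu$ is stably linearizable over $\C$. The linearizing map, its inverse and the resulting projective representation are defined over a finitely generated $\Qbar$-subalgebra of $\C$. Specializing at a general closed point gives a stable linearization over $\Qbar$. As $\mathcal Q_\nu$ is $G$-anisotropic, this contradicts Theorem~\ref{thm:obs}. Assertion (iii) is proved. \qed

\subsection{Involutions}

We prove Theorem~\ref{thA}. Apply \S\ref{subsec:B} to the group of order~$2$, using the system of Remark~\ref{rmk:two}. Let $\sigma_\nu$ and $\sigma_\lin$ be the images of the generator. Only assertion (i) remains to be checked.

The generator negates the variable $e$ and fixes all other variables of $\mathcal Q_\nu$. Moreover $e$ occurs in only one form of $\mathcal Q_\nu$, namely $u^2-e^2-x_0y$, where $y$ is the corresponding auxiliary variable of Lemma~\ref{lem:join}. Let $\mathcal Q^-_\nu$ be the system obtained by deleting this form and the variable $e$. The explicit marked zero of $\mathcal Q_\nu$ gives a smooth zero $x^-$ of $\mathcal Q^-_\nu$, at which $u=1$ and $x_0=0$. Let $X^-_\nu=X(\mathcal Q^-_\nu)$, formed with the same $M$ and $\beta$. By Lemma~\ref{lem:sum}~(ii), this variety is rational over $\Q$.

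Over a dense open subset of $\A^{M+4}_\Q$, the variety $X_\nu$ is the hypersurface
\[
\sum_{j=1}^M\psi_je_j^2=f
\]
in $X^-_\nu\times\A^M$, where $f=\sum_j\psi_j\,(u^2-x_0y)(\mathbf x_j)$. The function $f$ is nonzero on $X^-_\nu$, since it takes the value $\psi_1$ at $(x^-,0,\dots,0)$. The field
\[
N=\Q(X^-_\nu)(e_2/e_1,\dots,e_M/e_1)
\]
is fixed by the involution and contains $e_1^2=f\big/\sum_j\psi_j(e_j/e_1)^2$. Hence $[\Q(X_\nu):N]\leq2$, and $N$ is the field of invariants. It has transcendence degree $M-1$ over $\Q(X^-_\nu)$ and is generated by $M-1$ elements. It is therefore purely transcendental over $\Q(X^-_\nu)$, and hence over $\Q$. \qed

\begin{proof}[Proof of the corollary to Theorem~\ref{thA}]
Assertions (ii) and (iii) remain true when variables with trivial action are added. In every large dimension, a solution of the conjugacy problem would thus decide membership in $A$.

For a given involution $\sigma$ and a given $\delta$, consider the statement that some birational map, of degree at most $\delta$ and with inverse of degree at most $\delta$, conjugates $\sigma$ into $\PGL_{d+1}$. It is a first-order statement about the field $\Qbar$, hence is decidable by quantifier elimination. A recursive bound on $\delta$ would therefore again decide membership in $A$.
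\end{proof}

\begin{rmk}
Although the actions $\rho_\nu$ are defined over $\Q$, the conjugating map in Theorem~\ref{thB}~(ii) is only obtained over $\Qbar$. This comes from the use of Tsen's theorem in Lemma~\ref{lem:conic}. Our results consequently apply over every field containing $\Qbar$, but the argument as given does not settle the conjugacy problem in $\Cr_d(\Q)$.
\end{rmk}

\end{document}
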